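\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{times}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}
\newcommand\E{\mathbb{E}}
\renewcommand\P{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\F{\mathbb{F}}
\newcommand\G{\mathbf{G}}
\newcommand\HH{\mathbf{H}}
\newcommand\LL{\mathbf{L}}
\newcommand\T{\mathbf{T}}
\newcommand\U{\mathbf{U}}
\newcommand\bS{\mathbf{S}}
\newcommand\kk{\mathbf{k}}
\newcommand\SL{\operatorname{SL}}
\newcommand\PSL{\operatorname{PSL}}
\newcommand\PGL{\operatorname{PGL}}
\newcommand\Mat{\operatorname{Mat}}
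\newcommand\diag{\operatorname{diag}}
\newcommand\Fr{\operatorname{Fr}}
\newcommand\eps{\varepsilon}

\title{Expansion in finite simple groups of Lie type\\ via interpolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the theorem of Breuillard, Green, Guralnick and Tao that two random elements of a finite simple (or semisimple) group of Lie type of bounded rank generate an expander, with polynomially small probability of failure. Polynomial interpolation takes the place of the Bourgain--Gamburd method. No product theorem, classification of subgroups or strongly dense free subgroup is needed, and all Lie types and characteristics are treated at once.
\end{abstract}

\section{Introduction and statement of results}\label{intro}

Our purpose is to give a short proof that random Cayley graphs of finite simple groups of Lie type of bounded rank are expanders. The Steinberg, Suzuki and Ree groups are included throughout, and the \emph{rank} of a group is that of the ambient algebraic group. As in \cite{bggt}, expansion is meant in the two-sided spectral sense.

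\begin{definition}[Spectral expansion]
A pair $\{a,b\}$ in a finite group $G$ is \emph{$\eps$-expanding} if the operator
$$ Tf(x) \coloneqq \tfrac14\big(f(xa)+f(xa^{-1})+f(xb)+f(xb^{-1})\big) $$
has norm at most $1-\eps$ on the functions of mean zero in $L^2(G)$.
\end{definition}

The result to be proved is due to Breuillard, Green, Guralnick and Tao \cite[Theorem 1.2]{bggt}.

\begin{theorem}[Expansion of random pairs]\label{main}
For every $r$ there are $C,\eps,\delta>0$ with the following property. In any finite simple group $G$ of Lie type of rank $r$, a uniformly random pair $\{a,b\}$ is $\eps$-expanding with probability at least $1-C|G|^{-\delta}$.
\end{theorem}

Their extension to almost direct products comes out of the same argument; see Theorem \ref{main2}. The earlier work closest to this paper is the following.

\begin{enumerate}
\item Bourgain and Gamburd \cite{bg} treated $\PSL_2(\F_p)$. Their method shows that the random walk avoids proper subgroups, flattens it by means of the Balog--Szemer\'edi--Gowers theorem and Helfgott's product theorem \cite{helfgott}, and ends with the multiplicity argument of Sarnak and Xue \cite{sx}. Breuillard, Green and Tao \cite{suzuki} applied it to the Suzuki groups.
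\item The proof in \cite{bggt} follows the same plan. It uses the general product theorem \cite{bgt,ps}, a description of the subgroups of $G$ such as that of Larsen and Pink \cite{lp}, Borel's theorem on word maps \cite{borel-free}, and the strongly dense free subgroups of \cite{dense}. The groups ${}^3D_4$, and $\operatorname{Sp}_4$ in characteristic $3$, need further arguments.
\item Becker and Breuillard \cite{bb1} used heights to prove that random walks on Zariski-dense subgroups of semisimple groups avoid subvarieties, uniformly in the generators and the field. With this they bound the number of non-expanding generating pairs much more sharply than Theorem \ref{main} does, and without special cases \cite{bb2}. That proof still rests on the Bourgain--Gamburd method, the product theorem and \cite{lp}.
\item Sabatini \cite{sabatini} reduced expansion in a quasirandom group to expansion in its simple quotients. His result on random generators takes Theorem \ref{main} as an input.
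\end{enumerate}

The proof below keeps only the final step of the Bourgain--Gamburd method. Its inputs are B\'ezout's inequality, textbook structure theory, and the Landazuri--Seitz lower bound for degrees of representations. The main point is that a single polynomial interpolation, in which the generators are among the variables, shows that the walk is already almost flat after $O(\log|G|)$ steps.

This kind of argument is borrowed from Sudan's list decoding algorithm \cite{sudan}, the expanders of Guruswami, Umans and Vadhan \cite{guv}, and the work of Dvir and Dvir--Wigderson on Kakeya sets and mergers \cite{dvir,dw}. We are not aware of an earlier application to word maps. It needs a non-concentration estimate which could be deduced from \cite[Theorem 1.3]{bb1}. However, we need this for just one pair of generators, which we are free to choose, and so we can prove it directly.

\medskip
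\emph{Remark.} Averaging over $a,b$ is essential to the method. Unlike that of Bourgain and Gamburd, it says nothing about a prescribed generating set. Nor do we reprove the variant for pairs $\{w_1(a,b),w_2(a,b)\}$ that is sketched in a remark in \cite{bggt}.

\medskip
\textsc{Notation.} Constants implied by $O(\cdot)$, $\ll$ and $\asymp$ depend only on the rank. The symbols $\P$ and $\E$ refer to uniform measure unless we say otherwise. Let $W_n$ be the set of all $4^n$ words of length $n$, reduced or not, in two letters and their inverses. For elements $a,b,g$ of a group put
$$ \mu_{a,b}^{(n)}(g) \coloneqq \P_{w\in W_n}(w(a,b)=g). $$
This is the $n$-fold convolution of the symmetric probability measure $\mu_{a,b}\coloneqq\mu^{(1)}_{a,b}$. For a measure $\nu$ and a unitary representation $\pi$ we write $\pi(\nu)\coloneqq\sum_g\nu(g)\pi(g)$.

The \emph{degree} of a closed subset of affine space is the sum of the degrees of all its irreducible components. With this convention, B\'ezout's inequality \cite[Theorem 1]{heintz} reads
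\begin{equation}\label{bezout}
\deg(V\cap V')\leq \deg V\cdot\deg V'.
\end{equation}

\section{An outline of the argument}\label{outline}

We start by recalling the standard description of $G$; see \cite[\S2.2]{gls}, and \cite[II.1]{jantzen} for the statements over $\Z$. Let $\kk$ be an uncountable algebraically closed field of the defining characteristic $p$. Let $\G=\G(\kk)$ be the simply connected simple algebraic group with the appropriate root system, and put $d\coloneqq\dim\G$. We realise $\G$ as a closed subgroup of $\SL_m\subset\Mat_m$, defined over $\Z$ by equations that depend only on the root system. In particular $m$, $\deg\G$ and $\deg\G^2$ are $O(1)$.

With finitely many exceptions, $G=\tilde G/Z(\tilde G)$ for a perfect group
$$ \tilde G=\{g\in\G:\sigma(g)=g\},\qquad \sigma=\rho\circ\Fr_q. $$
Here $q$ is a power of $p$, the map $\Fr_q$ raises matrix entries to the power $q$, and $\rho$ is the identity, a graph automorphism, or the exceptional isogeny of $B_2$, $F_4$ ($p=2$) or $G_2$ ($p=3$). Graph automorphisms are defined over $\Z$ and there are only three exceptional isogenies. Hence \emph{$\sigma$ is given by polynomials of degree $O(q)$}. The order formulae give
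\begin{equation}\label{order}
|G|\asymp|\tilde G|\asymp q^d.
\end{equation}
For twisted groups our $q$ is not the field size used in \cite{bggt}: in that notation our groups include ${}^3D_4(q^3)$ and ${}^2B_2(2q^2)$. Enlarging $C$ makes Theorem \ref{main} vacuous for groups of bounded order, so we assume that $q$ is large in terms of the rank.

The proof has three ingredients. The first follows from the bounds of Landazuri and Seitz \cite{ls} for projective representations of $G$.

\begin{proposition}[Quasirandomness]\label{quasi}
Every non-trivial irreducible complex representation of $\tilde G$ has dimension $\gg q$.
\end{proposition}

The other two will be proved in full.

\begin{proposition}[Schwartz--Zippel estimate]\label{sz}
If a polynomial $Q$ on $\Mat_m^2$ of degree at most $D$ does not vanish identically on $\G^2$, then
$$ \P_{a,b\in\tilde G}(Q(a,b)=0)\ll D/q. $$
\end{proposition}

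\begin{proposition}[Non-concentration]\label{nonc}
There is $c>0$, depending only on the rank, for which the following holds. If a polynomial $P$ on $\Mat_m^3$ of degree at most $D$ does not vanish identically on $\G^3$, then for every $n\geq1$
$$ \P_{w\in W_n}\big(P(x,y,w(x,y))=0\text{ for all }x,y\in\G\big)\ll De^{-cn}. $$
\end{proposition}

They fit together as follows. The triples $(a,b,g)$ at which $\mu^{(n)}_{a,b}(g)$ is far above average form a sparse subset of $\tilde G^3$. Some polynomial $P$ of degree much smaller than $q$ therefore vanishes on all of them. When $n$ is a large multiple of $\log q$, Proposition \ref{nonc} shows that $P(x,y,w(x,y))$ is a non-zero function for nearly every $w\in W_n$, and by Proposition \ref{sz} it then rarely vanishes on $\tilde G^2$. So the walk rarely lands at a point of large mass, and quasirandomness turns this into a spectral gap.

Section \ref{interp-sec} carries out this deduction. Propositions \ref{sz} and \ref{nonc} are proved in Sections \ref{sz-sec} and \ref{nonc-sec}, which completes the proof of Theorem \ref{main}. Section \ref{prod-sec} deals with products.

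\section{The interpolation argument}\label{interp-sec}

We first show that the graphs of most word maps spend little time in any given sparse set.

\begin{proposition}[Words avoid sparse sets]\label{sparse}
Let $n\geq1$ and $0<\eta\leq1$, and let $\Omega\subset\tilde G^3$ have size at most $\eta|\tilde G|^3$. Then all but a proportion $O(qe^{-cn})$ of the words $w\in W_n$ satisfy
$$ \P_{a,b\in\tilde G}\big((a,b,w(a,b))\in\Omega\big)\ll n\,\eta^{1/(3d)}. $$
\end{proposition}

\begin{proof}
We may assume that $\Omega$ is non-empty. Choose $3d$ matrix coordinates that are algebraically independent on $\G^3$, and put $N\coloneqq\lfloor|\Omega|^{1/(3d)}\rfloor$. There are $(N+1)^{3d}>|\Omega|$ monomials in these coordinates with all exponents at most $N$. Hence some non-trivial linear combination $P$ of them vanishes on $\Omega$. It does not vanish identically on $\G^3$, and by \eqref{order} its degree is at most
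$$ D\coloneqq 3dN\ll q\,\eta^{1/(3d)}. $$

Since inversion in $\SL_m$ is polynomial of degree $m-1$, the function $P(x,y,w(x,y))$ is given by a polynomial of degree at most $mnD$. By Proposition \ref{nonc}, it vanishes identically on $\G^2$ for only a proportion $O(qe^{-cn})$ of words. For any other word, Proposition \ref{sz} shows that it vanishes at a proportion $O(nD/q)$ of the pairs $(a,b)\in\tilde G^2$. These include all pairs with $(a,b,w(a,b))\in\Omega$.
\end{proof}

Next is the multiplicity argument of Sarnak--Xue \cite{sx} and Gowers \cite{gowers}.

\begin{lemma}\label{planch}
Let $\nu$ be a probability measure on a finite group $\Gamma$, let $M>0$, and let $A\coloneqq\{g:\nu(g)>M/|\Gamma|\}$. Then every irreducible unitary representation $\pi$ of $\Gamma$ satisfies
$$ \|\pi(\nu)\|\leq\nu(A)+(M/\dim\pi)^{1/2}. $$
\end{lemma}

\begin{proof}
The restriction of $\nu$ to $A$ contributes at most $\nu(A)$. For the restriction $\nu'$ to the complement, Plancherel's formula gives
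$\dim\pi\cdot\|\pi(\nu')\|^2\leq|\Gamma|\sum_g\nu'(g)^2\leq M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $n\coloneqq\lceil 2c^{-1}\log q\rceil$ and $\gamma\coloneqq1/(14d)$. For $a,b\in\tilde G$ let
$$ A_{a,b}\coloneqq\{g\in\tilde G:\mu^{(n)}_{a,b}(g)>q^{1/2}/|\tilde G|\}. $$
Then $|A_{a,b}|\leq q^{-1/2}|\tilde G|$, so Proposition \ref{sparse} applies to $\Omega\coloneqq\{(a,b,g):g\in A_{a,b}\}$ with $\eta=q^{-1/2}$. It gives
\begin{equation}\label{heavy}
\begin{split}
\E_{a,b}\,\mu^{(n)}_{a,b}(A_{a,b})&=\E_{w\in W_n}\P_{a,b}\big((a,b,w(a,b))\in\Omega\big)\\
&\ll q^{-1}+nq^{-1/(6d)}\ll q^{-2\gamma}.
\end{split}
\end{equation}
By Markov's inequality, $\mu^{(n)}_{a,b}(A_{a,b})\leq q^{-\gamma}$ for all but a proportion $O(q^{-\gamma})$ of pairs.

Fix a pair satisfying this bound, and let $\pi$ be a non-trivial irreducible unitary representation of $\tilde G$. The operator $\pi(\mu_{a,b})$ is self-adjoint, so Lemma \ref{planch} and Proposition \ref{quasi} yield
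$$ \|\pi(\mu_{a,b})\|^n=\|\pi(\mu_{a,b}^{(n)})\|\leq q^{-\gamma}+O(q^{-1/4})\leq q^{-\gamma/2}. $$
As $n\leq3c^{-1}\log q$, we obtain $\|\pi(\mu_{a,b})\|\leq e^{-c\gamma/6}$.

The functions of mean zero on $G$ form a direct sum of such representations $\pi$. Thus the image of $\{a,b\}$ in $G$ is $\eps$-expanding with $\eps=1-e^{-c\gamma/6}$. Finally, a uniform pair in $\tilde G$ projects to a uniform pair in $G$, and $q^{-\gamma}\ll|G|^{-\gamma/d}$ by \eqref{order}.
\end{proof}

\section{The Schwartz--Zippel estimate}\label{sz-sec}

Proposition \ref{sz} is also proved in \cite{bggt}, by parametrising the large Bruhat cell in each family of groups. The usual way of counting points with B\'ezout's inequality covers all the families together.

\begin{proof}[Proof of Proposition \ref{sz}]
The finite set $\tilde G^2$ is cut out of $\G^2$ by the entries of $\sigma(x)-x$ and $\sigma(y)-y$. These are polynomials of degree at most $K$, where $1\leq K\ll q$. We claim that every non-empty closed set $V\subset\G^2$ satisfies
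$$ |V\cap\tilde G^2|\leq K^{\dim V}\deg V. $$
We induct on $\dim V$, the case of dimension zero being clear. Summing over components, we may assume that $V$ is irreducible of positive dimension. Then $V$ is infinite, so one of the above polynomials does not vanish identically on it. The zero set of this polynomial in $V$ contains $V\cap\tilde G^2$, has smaller dimension, and has degree at most $K\deg V$ by \eqref{bezout}. The claim follows.

The zero set of $Q$ in $\G^2$ has dimension at most $2d-1$ and degree $O(D)$. It therefore contains $O(Dq^{2d-1})$ points of $\tilde G^2$, and we conclude by \eqref{order}.
\end{proof}

\section{Non-concentration on subvarieties}\label{nonc-sec}

This section proves Proposition \ref{nonc}; the finite group plays no part in it. As in \cite{borel-free,dense}, we learn about the generic pair in $\G^2$ by examining a special one. For that pair we follow the route of \cite{bb1}, from a spectral gap on coset spaces to a bound for subvarieties, and Lemmas \ref{cosets} and \ref{varieties} are special cases of the results there. The pair is chosen so that the gap comes from a free group acting on a single copy of $\SL_2$.

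Fix a maximal torus $\T$ and a Borel subgroup $\T\U$ of $\G$, with root groups $\U_\beta=x_\beta(\kk)$. Let $\theta$ be the highest root, so that $\U_\theta$ is central in $\U$. We identify $\bS\coloneqq\langle\U_\theta,\U_{-\theta}\rangle$ with $\SL_2(\kk)$. Each $t\in\T$ normalises $\bS$ and acts on it as conjugation by $\diag(\theta(t),1)$.

\begin{lemma}[A good pair]\label{pair}
There are $a,b\in\G$ and a positive integer $\ell=O(1)$ such that:
\begin{enumerate}
\item $a$ and $a'\coloneqq b^\ell ab^{-\ell}$ freely generate a free subgroup $F$ of $\T\bS$;
\item if a closed subgroup $\HH$ of $\G$ does not contain $\bS$, then $F\cap\HH$ is cyclic \textup{(}possibly trivial\textup{)};
\item $\langle a,b\rangle$ is Zariski-dense in $\G$.
\end{enumerate}
\end{lemma}

\begin{proof}
We begin by finding an $\ell$-th root of $x_\theta(1)$ that involves all the other positive roots. Choose a cocharacter $\lambda$ of $\T$, depending only on the root system, that is orthogonal to $\theta$ and to no other positive root. (In rank one, $\lambda=0$.) Choose a prime $\ell=O(1)$ different from $p$ and larger than every $|\langle\beta,\lambda\rangle|$. Let $s\coloneqq\lambda(\zeta)$, where $\zeta$ is a primitive $\ell$-th root of unity. Then $s^\ell=1$, and $\theta$ is the only positive root $\beta$ with $\beta(s)=1$. Put
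$$ v\coloneqq\prod_{\beta>0,\ \beta\neq\theta}x_\beta(1), $$
in some fixed order.

The element $(sv)^\ell$ lies in $\U$ and commutes with $sv$. On the successive quotients of the filtration of $\U$ by height, conjugation by $sv$ multiplies the $\beta$-coordinate by $\beta(s)$. A root of least height occurring in $(sv)^\ell$ can therefore only be $\theta$, and so $(sv)^\ell\in\U_\theta$. For $z\in\U_\theta$ we have $(svz)^\ell=(sv)^\ell z^\ell$. Since $\ell\neq p$, we can choose $z$ so that $(svz)^\ell=x_\theta(1)$.

Now take $\xi\in\overline{\F}_p\setminus\{0,\pm1\}$. The unipotent matrix
$$ u\coloneqq\begin{pmatrix}1-\xi&\xi\\-\xi&1+\xi\end{pmatrix}\in\bS $$
equals $hx_\theta(1)h^{-1}$ for some $h\in\bS$, and neither $u$ nor $u^{-1}$ has a zero entry. Define $b\coloneqq h(svz)h^{-1}$, so that $b^\ell=u$. Let $a\in\T\cong(\kk^\times)^r$ have coordinates that are algebraically independent over $\overline{\F}_p$. Then $\langle a\rangle$ is dense in $\T$, and $\tau\coloneqq\theta(a)$ is transcendental over $\overline{\F}_p$.

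(i) A non-trivial reduced word in $a$ and $a'=uau^{-1}$ has the form
$$ u^{e_0}a^{j_1}u^{e_1}\cdots a^{j_k}u^{e_k}, $$
where $k\geq1$, all $j_i\neq0$, and $e_i=\pm1$ for $0<i<k$. Conjugation on $\bS$ defines a homomorphism $\T\bS\to\PGL_2(\kk)$. Represent the image of $a^j$ by $\diag(\tau^j,1)$ if $j>0$, and by $\diag(1,\tau^{-j})$ if $j<0$. The image of the word is then represented by a polynomial in $\tau$ over $\Mat_2(\overline{\F}_p)$ whose top coefficient is
$$ u^{e_0}E_1u^{e_1}\cdots E_ku^{e_k},\qquad E_i\in\{\diag(1,0),\diag(0,1)\}. $$
This coefficient has rank one, because $u^{\pm1}$ has no zero entry. So the representing matrix is not scalar, and the word is not the identity.

(ii) Otherwise $F\cap\HH$ is a non-abelian free group, and so is its commutator subgroup. The latter lies in $\bS\cap\HH$, since $\T\bS/\bS$ is abelian. But a proper closed subgroup of $\SL_2$ has dimension at most two, and is thus virtually solvable \cite[11.6]{borel}.

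(iii) The closure $\LL$ of $\langle a,b\rangle$ contains $\T$, and it contains $\bS$ by (ii). Hence it contains $h$, $s$ and $z$, and therefore $v$. A closed subgroup of $\U$ normalised by $\T$ is the product, in any order, of the root groups that it contains \cite[14.4]{borel}. Factorisation into root elements in a given order is unique, and $\LL\cap\U$ contains both $v$ and $\U_\theta$, so $\LL\supset\U$. Thus $\LL$ is a standard parabolic subgroup containing $\U_{-\theta}$. As $\theta$ involves every simple root, $\LL=\G$.
\end{proof}

Fix this pair for the rest of the section, and write $\mu^{(n)}\coloneqq\mu^{(n)}_{a,b}$.

\begin{lemma}[Escape from cosets]\label{cosets}
There is $c_0>0$, depending only on the rank, such that $\mu^{(n)}(g\HH)\leq e^{-c_0n}$ for all $n\geq0$, all $g\in\G$ and all proper closed subgroups $\HH$ of $\G$.
\end{lemma}

\begin{proof}
Regard $X\coloneqq\G/\HH$ as a discrete set. For real $f\in\ell^2(X)$ put
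$$ \Delta(f)\coloneqq\big(\|af-f\|^2+\|bf-f\|^2\big)^{1/2}. $$
Let $B_j$ be the set of products of at most $j$ of the elements $a^{\pm1},b^{\pm1}$. By the triangle inequality, $\|gf-f\|\leq j\Delta(f)$ for $g\in B_j$. We shall show that $\|f\|\ll\Delta(f)$.

First let $Y\subset X$ be the set of points not fixed by $\bS$. Here we use a form of Kesten's estimate \cite{kesten}. The group $F$ normalises $\bS$, so it acts on $Y$, and by Lemma \ref{pair}(ii) the stabilisers are cyclic. Each component of the $4$-regular Schreier graph of $a,a'$ on $Y$ therefore has at most one cycle. Orient this cycle cyclically and all other edges towards it; in a tree, orient all edges towards a chosen vertex. Every vertex then has at most one outgoing edge and at least three incoming ones. Summing the inequality $|f(x)-f(y)|^2\geq\frac12f(y)^2-f(x)^2$ over the edges $x\to y$, we get
\begin{equation}\label{tree}
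\tfrac12\|f1_Y\|^2\leq\|af-f\|^2+\|a'f-f\|^2\ll\Delta(f)^2.
\end{equation}

Next we cover $X$ by boundedly many translates of $Y$. The groups $\LL_j\coloneqq\langle g\bS g^{-1}:g\in B_j\rangle$ are closed and connected \cite[2.2]{borel}, and they increase with $j$. Comparing dimensions, we find $j\leq d$ with $\LL_j=\LL_{j+1}$. This group is normalised by $a$ and $b$, hence by $\G$, and so it equals $\G$. No point of $X$ is fixed by $\G$, so every point is moved by $g\bS g^{-1}$ for some $g\in B_d$. In other words $X=\bigcup_{g\in B_d}gY$. By \eqref{tree},
$$ \|f\|\leq\sum_{g\in B_d}\|(g^{-1}f)1_Y\|\leq|B_d|\big(\|f1_Y\|+d\Delta(f)\big)\ll\Delta(f). $$

Finally, consider the self-adjoint operator $T_X\coloneqq\frac14(a+a^{-1}+b+b^{-1})$ on $\ell^2(X)$. Applying the last bound to $|f|$ gives
$$ |\langle T_Xf,f\rangle|\leq\langle T_X|f|,|f|\rangle=\|f\|^2-\tfrac14\Delta(|f|)^2\leq e^{-c_0}\|f\|^2 $$
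for some $c_0\gg1$. Hence $\|T_X\|\leq e^{-c_0}$. Since $\mu^{(n)}(g\HH)$ is a matrix entry of $T_X^n$, the lemma follows.
\end{proof}

To pass from cosets to subvarieties we intersect translates and induct on the dimension, a device going back to Eskin, Mozes and Oh \cite{emo}.

\begin{lemma}[Escape from subvarieties]\label{varieties}
There is $c>0$, depending only on the rank, such that $\mu^{(n)}(V)\ll e^{-cn}\deg V$ for all $n\geq0$ and all proper closed subsets $V$ of $\G$.
\end{lemma}

\begin{proof}
Left translations are linear on $\Mat_m$, so they preserve degree. Fix $k\geq0$ and put $\kappa\coloneqq e^{-c_0k}$. We claim that for $0\leq j<d$,
\begin{equation}\label{ind}
\mu^{((j+1)k)}(V)\leq2\kappa^{1/2^j}\deg V\qquad\text{whenever }\dim V\leq j.
\end{equation}
At each stage it is enough to treat irreducible $V$. The case $j=0$ is Lemma \ref{cosets} with $\HH$ trivial.

Let $j\geq1$, and let $g,g',h$ be independent, with laws $\mu^{(k)},\mu^{(k)},\mu^{(jk)}$ respectively. The Cauchy--Schwarz inequality in $h$ gives
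$$ \mu^{((j+1)k)}(V)^2=\P(gh\in V)^2\leq\P\big(h\in g^{-1}V\cap g'^{-1}V\big). $$
The two translates coincide only if $g'g^{-1}$ lies in the proper closed subgroup $\{x\in\G:xV=V\}$. By Lemma \ref{cosets}, this has probability at most $\kappa$. Otherwise their intersection has dimension at most $j-1$, and degree at most $(\deg V)^2$ by \eqref{bezout}. By induction, the right-hand side is at most
$$ \kappa+2\kappa^{1/2^{j-1}}(\deg V)^2\leq4\kappa^{1/2^{j-1}}(\deg V)^2, $$
which proves \eqref{ind}.

Now take $k=\lfloor n/d\rfloor$ and $j=d-1$. Conditioning on the first $n-dk$ letters of the word replaces $V$ by a translate, so the lemma holds with $c=c_0/(2^{d-1}d)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nonc}]
Let $W'\subset W_n$ be the set of words for which $P(x,y,w(x,y))$ vanishes on $\G^2$. Let $R_1,\dots,R_N$ be a basis for the functions on $\G$ given by polynomials of degree at most $D$. On $\G^3$ we can write $P(x,y,z)=\sum_if_i(x,y)R_i(z)$, where the $f_i$ lie in the integral domain $\kk[\G^2]$ and are not all zero. They give a linear relation among the $N$ rows of the matrix
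$$ \big(R_i(w(x,y))\big)_{1\leq i\leq N,\ w\in W'}. $$
All its $N\times N$ minors therefore vanish on $\G^2$, and so its rows remain dependent when evaluated at the pair $(a,b)$. That is, some non-trivial $\kk$-linear combination of the $R_i$ vanishes at $w(a,b)$ for every $w\in W'$. Its zero set $V$ is a proper closed subset of $\G$ of degree $O(D)$. By Lemma \ref{varieties},
\[ |W'|/|W_n|\leq\mu^{(n)}(V)\ll De^{-cn}. \qedhere \]
\end{proof}

The proof of Theorem \ref{main} is now complete.

\section{Products of finite simple groups}\label{prod-sec}

Applying Proposition \ref{sparse} to one factor at a time also recovers the semisimple case \cite[Section 8]{bggt}.

\begin{theorem}[Expansion of random pairs in products]\label{main2}
For every $r$ there are $C,\eps,\delta>0$ with the following property. Let $G$ be a central quotient of a direct product of finite quasisimple groups of Lie type, of total rank $r$, and let $S$ be its smallest simple factor. Then a uniformly random pair in $G$ is $\eps$-expanding with probability at least $1-C|S|^{-\delta}$.
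\end{theorem}

\begin{proof}
We may assume that $|S|$ is large. Passing to a cover, we may also assume that $G=\tilde G_1\times\dots\times\tilde G_k$, where $k\leq r$ and each $\tilde G_i$ is as in Section \ref{outline}, with parameters $q_i$ and $d_i$. By a union bound over subproducts, it suffices to control the irreducible representations that are non-trivial on every factor. These have dimension $\gg q\coloneqq\max_iq_i$.

Put $d\coloneqq\max_id_i$ and $\eta\coloneqq q^{-1/(2k)}$. Let $c$ be valid in Proposition \ref{sparse} for every factor, and choose $n=O(\log q)$ with $|G|qe^{-cn}\leq q^{-1}$. Let $A_{a,b}\coloneqq\{g:\mu_{a,b}^{(n)}(g)>q^{1/2}/|G|\}$. For $g$ in the support of $\mu^{(n)}_{a,b}$ we have $\mu^{(n)}_{a,b}(g)=p_1\cdots p_k$, where
$$ p_i\coloneqq\P_{w\in W_n}\big(w(a_i,b_i)=g_i\ \big|\ w(a_j,b_j)=g_j\text{ for all }j<i\big). $$
So if $g\in A_{a,b}$, then for some $i$ we have
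\begin{equation}\label{cond}
p_i>1/(\eta|\tilde G_i|).
\end{equation}

Fix $i$ and the pairs $(a_j,b_j)$ with $j<i$. For each attainable value $h$ of $(g_j)_{j<i}$, the triples $(a_i,b_i,g_i)$ satisfying \eqref{cond} form a set $\Omega_h$ of size at most $\eta|\tilde G_i|^3$. There are at most $|G|$ such sets. Hence only a proportion $O(q^{-1})$ of words are exceptional in Proposition \ref{sparse} for at least one of them. Any other word $w$ determines $h=(w(a_j,b_j))_{j<i}$, independently of $(a_i,b_i)$. For this word, \eqref{cond} holds at $g=w(a,b)$ for a proportion $O(n\eta^{1/(3d)})$ of the pairs $(a_i,b_i)$.

Averaging, and summing over $i$, we obtain
$$ \E_{a,b}\,\mu_{a,b}^{(n)}(A_{a,b})\ll q^{-1}+nq^{-1/(6kd)}\ll q^{-2\gamma},\qquad\gamma\coloneqq1/(14kd). $$
This is the analogue of \eqref{heavy}. As before, Markov's inequality and Lemma \ref{planch} give a uniform gap outside a proportion $O(q^{-\gamma})=O(|S|^{-\gamma/d})$ of pairs.
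\end{proof}

\end{document}
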